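# Approximate Counting of Matchings in Linear Hypergraphs: A Log-Concavity Dichotomy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly when weighted matchings can be counted approximately in linear hypergraphs with unrestricted degrees and edge sizes. More generally, we classify packing problems built from arbitrary weighted gadgets, any two of which share at most one vertex. If the monomer polynomial of every gadget is log-concave on $[1,\infty)^n$, then there is an FPRAS. If a single gadget fails this test and arbitrarily long edges are allowed, however small their positive weights, then approximation within an exponential factor is NP-hard. The tractable side contains both the number of matchings of a graph and the permanent. As one consequence, the matching polynomial of linear hypergraphs has a computational threshold at monomer activity exactly $4^{1/5}$.

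## 1 Introduction

Matchings in graphs can be counted approximately at every fixed activity, whatever the degrees [12]. For hypergraphs, the border between easy and hard cases is much less clear. Dudek, Karpinski, Ruciński and Szymańska [8] gave an approximation scheme for 3-uniform hypergraphs of maximum degree three. They asked what happens for larger degrees, and for generic classes of hypergraphs with no degree bound.

We study *linear* hypergraphs, in which two edges share at most one vertex. We let the activity of an edge depend on its size and locate the border exactly. If infinitely many sizes are allowed, approximation is possible precisely when every edge of size $k$ has activity at most $1/(k-1)$, unless NP = RP.

This is a special case of a dichotomy in which edges are replaced by arbitrary weighted gadgets. One analytic property decides the complexity: log-concavity of the polynomial that records the uncovered vertices. It is inherited from the gadgets by the whole system, and it yields an algorithm. When it fails, long edges turn the failure into a hard maximization problem.

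Section 2 fixes the notation and reviews earlier work. Section 3 states and proves the results. Section 4 describes their limits and some open questions.

## 2 Preliminaries

A *matching* in a hypergraph is a set of pairwise disjoint edges. If each edge $e$ has an *activity* $\lambda_e\ge0$, the *partition function* is the sum of $\prod_{e\in M}\lambda_e$ over all matchings $M$. An *FPRAS* for a quantity $Z\ge0$ is a randomized algorithm that returns $\hat Z$ with $|\hat Z-Z|\le\epsilon Z$, with probability at least $3/4$, in time polynomial in $1/\epsilon$ and the input size. An *FPTAS* is its deterministic counterpart.

**Definition 1.** A *molecule* $B$ is a finite set $V_B$ with a function $w_B:2^{V_B}\to\mathbb Q_{\ge0}$ that is not identically zero. A *system* $\mathcal S$ is a finite set $V$ with a list of molecules satisfying $V_B\subseteq V$. It is *linear* if any two molecules on the list share at most one vertex. A *packing* is a choice of pairwise disjoint sets $S_B\subseteq V_B$, one for each molecule. The *monomer polynomial* of $\mathcal S$ is
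$$Z_{\mathcal S}(x)=\sum_{\text{packings}}\ \prod_B w_B(S_B)\prod_{v\notin\bigcup_B S_B}x_v .$$
We put $Z(\mathcal S)=Z_{\mathcal S}(1,\dots,1)$.

A molecule is presented by listing its sets of positive weight, with the weights in binary. Its own monomer polynomial is $P_B(x)=\sum_S w_B(S)\prod_{v\in V_B\setminus S}x_v$. An edge of size $k$ and activity $\lambda$ is the molecule $E(k,\lambda)$ with polynomial $x_1\cdots x_k+\lambda$. For a system of edges, $Z(\mathcal S)$ is the partition function of matchings.

**Definition 2.** A molecule $B$ is *tame* if $\log P_B$ is concave on $[1,\infty)^{V_B}$.

For a family $\mathcal F$ of molecules, $\#\mathrm{Pack}(\mathcal F)$ is the problem of computing $Z(\mathcal S)$ for linear systems of copies of members of $\mathcal F$. The family *has long edges* if for arbitrarily large $k$ it contains some $E(k,\lambda)$ with $\lambda>0$. We call the problem *inapproximable* if, for some $c>0$, approximation within a factor $e^{c|V|}$ is NP-hard. This excludes an FPRAS unless NP = RP.

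Three lines of earlier work are closest to ours.

(i) *Bounded degrees.* The FPTAS of [8] was followed by those of Liu and Lu [14] and of Song, Yin and Zhao [18]. For edge size $k\ge3$ and maximum degree $r$, the latter covers all activities below $\lambda_c=(k-1)^{k-1}/((r-1)(k-2)^k)$. Hardness is proved there above roughly $2\lambda_c$. For $r=2$ the threshold is exactly $\lambda_c$, by Weitz [19], Sly [16], and Sly and Sun [17].

(ii) *Spectral conditions.* Chen, Chen, Chen, Yin and Zhang [6] gave a matrix criterion for rapid mixing. Göbel et al. [9] reproved it by the Bochner method. The criterion holds for linear hypergraphs with $\lambda_e(|e|-1)\le1-\delta$. Thus the algorithmic halves of Corollaries 4 and 5 below are essentially due to [6]. What is new in those corollaries is that the bound is exact for each edge size separately.

(iii) *Hard constraints.* Jerrum, Sinclair and Vigoda [13] gave an FPRAS for the permanent. It was recently extended to common bases of two matroids by OpenAI [15] and by Chen and Liu [7]. Chen and Liu treat pairs of polynomials that are log-concave on the whole positive orthant, or that satisfy a curvature condition. They also show that their curvature threshold cannot be lowered for general measures.

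The polynomial of an edge with $k\ge2$ and $\lambda>0$ is never log-concave on the whole orthant. Tameness is a weaker requirement, and it suffices only because of linearity. Indeed, $t$ copies of $E(k,\lambda)$ on the same vertex set behave like $E(k,t\lambda)$.

## 3 Main Result and the Proof

**Theorem 3.**

(a) *The algorithm* CountPackings *of Section 3.1 is an FPRAS for $Z(\mathcal S)$ on all linear systems of tame molecules.*

(b) *If $\mathcal F$ has long edges and contains a molecule that is not tame, then $\#\mathrm{Pack}(\mathcal F)$ is inapproximable. This holds already for systems of bounded degree built from at most three members of $\mathcal F$.*

Part (a) places no bound on the degrees, the sizes of the molecules or their weights. For matchings we obtain two exact thresholds. In the first, the activities of the edges present are supplied with the input.

**Corollary 4.** *Let $\lambda_2,\lambda_3,\dots$ be nonnegative rationals, infinitely many of them positive, and give each edge of size $k$ activity $\lambda_k$. The partition function of linear hypergraphs has an FPRAS if $\lambda_k\le1/(k-1)$ for all $k$. Otherwise it is inapproximable.*

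**Corollary 5.** *Fix a rational $x>0$. On linear hypergraphs, the matching polynomial $\sum_M x^{|V\setminus\bigcup M|}$ has an FPRAS if $x>4^{1/5}$ and is inapproximable if $x<4^{1/5}$.*

The proof also gives a structural result, which can be viewed as a log-concave analogue of the Heilmann–Lieb theorem [11].

**Theorem 6.** *If $\mathcal S$ is a linear system of tame molecules and $Z(\mathcal S)>0$, then $\log Z_{\mathcal S}(x)$ is concave on $[1,\infty)^V$.*

For Theorem 3(a) we soften the disjointness constraint and then minimize a capacity in the sense of Gurvits [10]. This two-step scheme is that of Chen and Liu [7]. To bound the spectral gap we square the generator, as in [5, 9]. The new ingredient is an inequality for updates of whole molecules, in which linearity turns all interactions into one square per vertex.

For Theorem 3(b) we reduce from MAX-CUT by coupling gadgets that have several phases, as in [16]. Here the phases come from the observation that long edges compute a Legendre transform.

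### 3.1 Proof of Theorem 3(a) – Sketch and Preliminaries

Let $P\ne0$ be a multiaffine polynomial with nonnegative coefficients, and let $x>0$. Choose a monomial with probability proportional to its value at $x$, and let $X_v$ indicate that it contains $x_v$. Differentiation gives
$$x_ux_v\,\partial_u\partial_v\log P=\operatorname{Cov}(X_u,X_v)-\mathbf 1_{u=v}\,\mathbb EX_v .$$
Hence $\log P$ is concave on $[1,\infty)^V$ if and only if, for all $x\ge1$ and all real vectors $b$,
$$\operatorname{Var}\Big(\sum_v b_vX_v\Big)\le\sum_v b_v^2\,\mathbb EX_v. \tag{1}$$

Call a molecule a *row* if all its sets of positive weight are singletons.

**Fact 7.** *The edge $E(k,\lambda)$ is tame if and only if $\lambda(k-1)\le1$. Every row is tame.*

*Proof.* For an edge, all the $X_v$ are equal, with mean $p=\prod_v x_v/(\prod_v x_v+\lambda)$. So (1) holds for all $b$ exactly when $k(1-p)\le1$, that is, when $\lambda(k-1)\le\prod_v x_v$.

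For a row, let $\pi_v=1-\mathbb EX_v$, so that $\sum_v\pi_v=1$. The variance in (1) is
$$\sum_{u<v}\pi_u\pi_v(b_u-b_v)^2\le\sum_{u<v}(\pi_u+\pi_v)(\pi_vb_u^2+\pi_ub_v^2)\le\sum_v b_v^2(1-\pi_v).\qquad\square$$

Corollary 4 follows from Theorem 3 and Fact 7. Corollary 5 is the case $\lambda_k=x^{-k}$, because $\max_{k\ge2}(k-1)^{1/k}=4^{1/5}$.

From now until the end of Section 3.2, $\mathcal S$ is a linear system of $m\ge1$ tame molecules on $n\ge1$ vertices.

**Definition 8.** The *soft model* has parameters $z_v,\delta_v\in(0,1]$ for $v\in V$. A state assigns to each molecule a pair $T_B\subseteq S_B\subseteq V_B$, with the sets $T_B$ pairwise disjoint. We say that $B$ *uses* $S_B$, *owns* $T_B$ and *borrows* $S_B\setminus T_B$. The weight of a state is
$$\prod_B\Big(w_B(S_B)\prod_{v\in T_B}(1-\delta_v)z_v\prod_{v\in S_B\setminus T_B}\delta_vz_v\Big).$$
Let $Y(z,\delta)$ be the total weight, and let $\mu$ be the resulting distribution on states of positive weight.

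Let $j_v$ be the number of users of $v$, and let $\xi_v$ indicate that $v$ has no owner. Summing over the owners gives
$$Y(z,\delta)=\sum_{(S_B)}\prod_Bw_B(S_B)\prod_v z_v^{j_v}\,h_{\delta_v}(j_v),\qquad h_\delta(j)=\delta^j+j(1-\delta)\delta^{j-1}. \tag{2}$$
Note that $h_\delta(j)=\mathbb P(\mathrm{Bin}(j,1-\delta)\le1)$. In particular, $h_\delta(0)=h_\delta(1)=1$.

The *block dynamics* picks a uniformly random molecule and resamples its pair from $\mu$, conditionally on all the other pairs. A step takes polynomial time. Put $z'_v=\delta_vz_v$ if another molecule owns $v$, and $z'_v=z_v$ otherwise. Choose $S_B$ with probability proportional to $w_B(S_B)\prod_{v\in S_B}z'_v$. Then let $B$ own each still unowned $v\in S_B$ independently with probability $1-\delta_v$. The chain is irreducible, because a molecule can always switch to borrowing any of its sets of positive weight.

The algorithm rests on two lemmas.

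**Lemma 9.** *For all $z,\delta\in(0,1]^V$:*

(i) *the block dynamics has spectral gap at least $\min_v\delta_v/m$;*

(ii) *$\operatorname{Var}_\mu(\sum_v b_v\xi_v)\le\sum_v b_v^2\,\mathbb E_\mu\xi_v$ for all real $b$.*

Choose an integer $W\ge1$, polynomial in the input size, such that every positive product $\prod_Bw_B(S_B)$ is at least $e^{-W}$, and $\prod_B\sum_Sw_B(S)\le e^W$. Given $0<\epsilon<1$, let all $\delta_v$ have a common value $\delta\le\epsilon^2/(2048\,n^2m^2)$. Put
$$L=\frac{16(W+1)}{\epsilon},\qquad \Psi(\theta)=\log Y(e^{-\theta},\delta)+\sum_v\theta_v,\qquad \Psi^*=\min_{\theta\in[0,L]^V}\Psi(\theta).$$
By (2), $\Psi$ is convex and $\partial_v\Psi=1-\mathbb Ej_v$.

**Lemma 10.** *If $Z(\mathcal S)>0$, then $-W\le\log Z(\mathcal S)\le\Psi^*\le\log Z(\mathcal S)+\epsilon/3$. If $Z(\mathcal S)=0$, then $\Psi^*<-W-2$.*

**Algorithm** CountPackings$(\mathcal S,\epsilon)$

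1. Put $N=\max(2,\sum_B|V_B|)$ and $\delta^{(i)}=(1-1/N)^i$. Let $\delta=\delta^{(\ell)}$ be the first term that is at most $\epsilon^2/(2048\,n^2m^2)$.
2. By projected gradient descent, find $\theta\in[0,L]^V$ with $\Psi(\theta)\le\Psi^*+\epsilon/12$. Put $z=e^{-\theta}$.
3. Compute $\hat\Psi$ with $|\hat\Psi-\Psi(\theta)|\le\epsilon/12$ by estimating the factors of
$$Y(z,\delta)=Y(z,1)\prod_{i<\ell}\frac{Y(z,\delta^{(i+1)})}{Y(z,\delta^{(i)})}.$$
4. Return $0$ if $\hat\Psi<-W-1$. Otherwise return $e^{\hat\Psi}$.

*Proof (of Theorem 3(a)).* The output is correct by Lemma 10, so it remains to implement Steps 2 and 3.

For all the parameters used, the least positive probability $\mu_{\min}$ has $\log(1/\mu_{\min})$ polynomial in the input size and $1/\epsilon$. The block dynamics is an average of orthogonal projections, so it has no negative eigenvalues. By Lemma 9(i), it comes within total variation distance $\epsilon'$ of $\mu$ after $O((m/\delta)\log(1/(\mu_{\min}\epsilon')))$ steps.

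Sampling therefore gives $\nabla\Psi$ to any inverse-polynomial accuracy, with high probability. The box has diameter $D=L\sqrt n$, and $\|\nabla\Psi\|\le m\sqrt n$. With gradient errors at most $\epsilon'/D$, the average of $O(D^2m^2n/\epsilon'^2)$ projected gradient iterates has value at most $\Psi^*+O(\epsilon')$. This implements Step 2.

In Step 3, the first factor $Y(z,1)=\prod_B\sum_Sw_B(S)\prod_{v\in S}z_v$ is explicit. The $i$-th ratio is the mean, in the soft model with parameter $\delta^{(i)}$, of
$$\prod_v h_{\delta^{(i+1)}}(j_v)\big/h_{\delta^{(i)}}(j_v).$$
Each factor lies between $(1-1/N)^{j_v}$ and $1$, and $\sum_vj_v\le N$. So the product lies in $[1/4,1]$. Since $\ell$ is polynomial, polynomially many samples suffice. All real numbers can be rounded to polynomially many bits. $\square$

*Proof (of Theorem 6).* Take $z_v=1/x_v$ and let $\delta\to0$. Since $Z(\mathcal S)>0$, the distribution $\mu$ converges to the distribution on packings defined by $Z_{\mathcal S}(x)$. In the limit, $\xi_v=X_v$ and Lemma 9(ii) becomes (1). $\square$

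**Remark 11.** Matchings in graphs are the case of the tame molecule $E(2,1)$.

For the permanent, replace each edge of weight $a$ in the bipartite graph by a path with weights $a,1,1$. This preserves the total weight of perfect matchings and removes all 4-cycles. The vertices on one side now define a linear system of rows on the other side, and its packings are the perfect matchings.

So Theorem 3(a) contains both problems, as well as every linear mixture of rows of arbitrary weights with tame edges of arbitrary sizes.

### 3.2 The Proofs of Lemmas 9 and 10

We work in $L^2(\mu)$. Let $\Pi_B$ be the conditional expectation given the pairs of all molecules other than $B$. Put $D_B=I-\Pi_B$ and $\mathcal L=\sum_BD_B$. The transition operator of the block dynamics is $I-\mathcal L/m$.

For $v\in V_B$, let $o_{B,v}$ indicate that $B$ owns $v$. Let $Q_{B,v}$ be the conditional expectation given all the other molecules and the bit $o_{B,v}$. Then $R_{B,v}=Q_{B,v}-\Pi_B=Q_{B,v}D_B$ is an orthogonal projection.

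The first claim uses only linearity.

**Claim 12.** *Let $B\ne C$ and let $F$ be any function. If $V_B\cap V_C=\emptyset$, then $\langle D_BF,D_CF\rangle\ge0$. If $V_B\cap V_C=\{v\}$, then*
$$\langle D_BF,D_CF\rangle\ge\mathbb E\big[\xi_v\,(R_{B,v}F)(R_{C,v}F)\big].$$

*Proof.* Condition on all molecules other than $B$ and $C$. In the first case $B$ and $C$ are independent, so $D_B$ and $D_C$ commute. A product of commuting orthogonal projections is positive semidefinite.

In the second case, drop the index $v$. The joint law of $B$ and $C$ is a product law conditioned on $o_Bo_C=0$. The operator $Q_B$ resamples $B$ from a law that depends only on $o_B$, and it preserves $o_B$. The operators $\Pi_C$ and $Q_C$ change only $C$, and they depend on $B$ only through $o_B$. Hence $Q_B$ commutes with $\Pi_C$ and $Q_C$. By symmetry, $Q_C$ commutes with $\Pi_B$. In the identity
$$D_BD_C=(I-Q_B)D_C+R_B(I-Q_C)+R_BR_C,$$
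the first two terms are therefore positive semidefinite. So $\langle D_BF,D_CF\rangle\ge\langle R_BF,R_CF\rangle$.

If a molecule other than $B$ owns $v$, then $o_B=0$ is forced and $R_BF=0$. Any owner of $v$ differs from $B$ or from $C$. Thus $(R_BF)(R_CF)$ vanishes unless $\xi_v=1$. $\square$

The second claim uses only tameness. Write $\delta_*=\min_v\delta_v$.

**Claim 13.** *For every $B$ and $F$,*
$$\sum_{v\in V_B}\|\xi_vR_{B,v}F\|^2\le(1-\delta_*)\|D_BF\|^2 .$$

*Proof.* Condition on all molecules other than $B$. Let $A\subseteq V_B$ be the set of vertices that none of them owns. For $v\in V_B\setminus A$ we have $\xi_v=0$.

The variables $X_v=\mathbf 1[v\notin S_B]$ have the law associated with $P_B$ at the point $x_v=1/z'_v\ge1$. So they satisfy (1). Put $p_v=\mathbb EX_v$. Given $S_B$, the variables $\xi_v$ with $v\in A$ are independent, with means $\delta_v+(1-\delta_v)X_v$. For $b\in\mathbb R^A$, the law of total variance and (1) give
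$$\begin{aligned}\operatorname{Var}\Big(\sum_v b_v\xi_v\Big)&\le\sum_v b_v^2\big[(1-\delta_v)^2p_v+\delta_v(1-\delta_v)(1-p_v)\big]\\&\le(1-\delta_*)\sum_v b_v^2\,\mathbb E\xi_v ,\end{aligned}$$
where we used $\mathbb E\xi_v=p_v+\delta_v(1-p_v)>0$.

Now take $b_v=\mathbb E[\xi_vD_BF]/\mathbb E\xi_v$. This is the value of $R_{B,v}F$ on the event $\xi_v=1$. Put $s=\sum_{v\in A}b_v^2\,\mathbb E\xi_v$. Since $D_BF$ has conditional mean zero,
$$s=\operatorname{Cov}\Big(D_BF,\sum_v b_v\xi_v\Big)\le\sqrt{\mathbb E(D_BF)^2}\,\sqrt{(1-\delta_*)s}.$$
Hence $s\le(1-\delta_*)\mathbb E(D_BF)^2$. Averaging over the conditioning proves the claim. $\square$

*Proof (of Lemma 9).* Expand $\|\mathcal LF\|^2$ and apply Claim 12. Complete the square at each vertex, and bound the added diagonal terms by Claim 13. This gives
$$\|\mathcal LF\|^2\ge\delta_*\langle F,\mathcal LF\rangle+\sum_v\Big\|\xi_v\sum_{B:\,v\in V_B}R_{B,v}F\Big\|^2. \tag{3}$$
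Applied to an eigenfunction, (3) shows that every nonzero eigenvalue of $\mathcal L$ is at least $\delta_*$. By irreducibility, the kernel of $\mathcal L$ consists of the constants. This proves (i).

For (ii), let $f=\sum_v b_v\xi_v$ and solve $\mathcal LF=f-\mathbb Ef$. If $v\notin V_B$, then $D_B\xi_v=0$. If $v\in V_B$, then $Q_{B,v}\xi_v=\xi_v$. Therefore
$$\operatorname{Cov}(f,\xi_v)=\langle\mathcal LF,\xi_v\rangle=\mathbb E\Big[\xi_v\sum_{B:\,v\in V_B}R_{B,v}F\Big].$$
By (3) and the Cauchy–Schwarz inequality, $\operatorname{Var}f\ge\sum_v\operatorname{Cov}(f,\xi_v)^2/\mathbb E\xi_v$. A second application gives
$$\operatorname{Var}f=\sum_vb_v\operatorname{Cov}(f,\xi_v)\le\Big(\sum_vb_v^2\,\mathbb E\xi_v\Big)^{1/2}(\operatorname{Var}f)^{1/2}.\qquad\square$$

We turn to Lemma 10. Put $\alpha_v=\mathbb P(j_v=0)$ and $\beta_v=\mathbb E(j_v-1)^+$, so that $\partial_v\Psi=\alpha_v-\beta_v$. The next claim says that a vertex cannot be both often unused and often overused.

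**Claim 14.** *If all $\delta_v$ equal $\delta\le1/2$, then $\alpha_v\beta_v\le8m^2\delta$ for every $v$ and every $z\in(0,1]^V$.*

*Proof.* Let $B_1,\dots,B_d$ be the molecules containing $v$. We may assume $d\ge1$. Replace $v$ in each $B_i$ by a new vertex $v_i$. The system remains linear.

Let $G(t_1,\dots,t_d)$ be the total weight of its soft model, with $z_{v_i}=t_i$ and the other parameters unchanged. By (2), $G$ is multiaffine with nonnegative coefficients. Neither $G$ nor the law of $(S_B)$ depends on $\delta_{v_i}$.

Let $\delta_{v_i}\to0$ in Lemma 9(ii). It follows that the indicators $X_i=\mathbf 1[v_i\text{ is unused}]$ satisfy (1) for all $t\in(0,1]^d$. Applied to two coordinates $i\ne j$, this gives $|\operatorname{Cov}(X_i,X_j)|\le\mathbb EX_i\,\mathbb EX_j$. Hence
$$\mathbb E X_iX_j\le2\,\mathbb EX_i\,\mathbb EX_j. \tag{4}$$

Put $\eta=\delta z_v$ and $y=(1-\delta)z_v$. Fix all variables except $t_i,t_j$ at $\eta$, and write $G=a_{00}+a_{10}t_i+a_{01}t_j+a_{11}t_it_j$. Inequality (4) at $t_i=t_j=1$ implies
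$$a_{00}a_{11}\le2(a_{00}+a_{10})(a_{00}+a_{01}).$$
At the point $(\eta,\dots,\eta)$ we have $a_{00}\le G$, $a_{10}\le\partial_iG$ and $a_{01}\le\partial_jG$. So at this point
$$G\,\partial_i\partial_jG=\partial_iG\,\partial_jG+a_{00}a_{11}-a_{10}a_{01}\le3(G+\partial_iG)(G+\partial_jG).$$
Let $g(t)=G(t,\dots,t)$. Summing over $i\ne j$ gives $gg''\le3(dg+g')^2$ at $t=\eta$.

Return to the original system. The states in which $v$ has no owner have total weight $g(\eta)$, and the others have total weight $yg'(\eta)$. In both expressions the exponent of $\eta$ counts the borrowers of $v$. Put $r=yg'(\eta)/g(\eta)$. Then $\alpha_v\le1/(1+r)$. Also, $\beta_v$ is at most the expected number of borrowers, so
$$\beta_v\le\frac{\eta(g'+yg'')}{g+yg'}\le\frac{\delta}{1-\delta}\cdot\frac{r+3(d+r)^2}{1+r}\le8d^2\delta(1+r).\qquad\square$$

*Proof (of Lemma 10).* By (2),
$$e^{\Psi(\theta)}=\sum_{(S_B)}\prod_Bw_B(S_B)\prod_vh_\delta(j_v)\,e^{\theta_v(1-j_v)}. \tag{5}$$
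For $\theta\ge0$, each packing contributes at least its own weight. So $e^{\Psi^*}\ge Z(\mathcal S)$. Also $\Psi(0)\le W$, and $Z(\mathcal S)\ge e^{-W}$ whenever $Z(\mathcal S)>0$. It therefore suffices to prove that
$$\Psi^*\ge-W-2\quad\Longrightarrow\quad Z(\mathcal S)\ge(1-\epsilon/4)e^{\Psi^*}.$$

Let $\theta$ be a minimizer and put $\tau=\epsilon/(16n)$. By Claim 14, $\min(\alpha_v,\beta_v)\le\tau$. Minimality gives $\alpha_v\le\beta_v$ when $\theta_v>0$, and $\alpha_v\ge\beta_v$ when $\theta_v<L$. By convexity,
$$L\sum_v(\beta_v-\alpha_v)^+=-\langle\nabla\Psi(\theta),\theta\rangle\le\Psi(0)-\Psi^*\le2W+2 .$$
It follows that $\sum_v\beta_v\le n\tau+\epsilon/8$ and $\sum_{v:\theta_v>0}\alpha_v\le n\tau$.

Hence, with probability at least $1-\epsilon/4$, all $j_v\le1$ and $j_v=1$ whenever $\theta_v>0$. The corresponding terms of (5) are packings, and each contributes exactly its own weight. $\square$

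### 3.3 The Proof of Theorem 3(b)

For $c>0$ and $s\ge0$ define
$$\psi_c(s)=\max_{x\ge1}\big[s\log x-c(x-1)\big]=\int_0^s\log^+(u/c)\,du .$$
Long edges can realize this function on all subsets of a vertex set at once.

**Lemma 15.** *For every $\zeta>0$ there is $K_0$ with the following property. Let $K\ge K_0$, $q>0$ and $0<\lambda\le1$, and let $N$ be sufficiently large. Then there is a linear $K$-uniform hypergraph $H$ on $N$ vertices such that, for every vertex set $U$,*
$$\big|\log Z(H[U])-\psi_{qN}(|U|)\big|\le\zeta N,$$
*where all edges have activity $\lambda$.*

*Proof.* If $q\ge1$, take no edges. Otherwise choose $T=\lceil27N/(\lambda q^K)\rceil$ independent uniform $K$-tuples of vertices.

If $|U|\ge qN$, the number of tuples inside $U$ has mean $T(|U|/N)^K\ge27N$. By Chernoff's bound, it deviates from its mean by more than a third of the mean with probability at most $2e^{-N}$. So with probability $1-o(1)$ this happens for none of the at most $2^N$ such sets.

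The expected number of tuples that repeat a vertex, or share two vertices with another tuple, is bounded as $N\to\infty$. With probability $1-o(1)$ there are at most $\sqrt N$ of them. Delete them to obtain a linear hypergraph $H$.

Let $e(U)$ be the number of edges inside $U$, and put $\Gamma(s)=\max(1,s/(qN))^K$. For large $N$,
$$\lambda e(U)\le56N\,\Gamma(|U|)\ \text{ for all }U,\qquad \lambda e(U)\ge N\,\Gamma(|U|)\ \text{ if }|U|\ge qN .$$
For $|U|<qN$, the upper bound follows by enlarging $U$ to size $\lceil qN\rceil$.

Let $s=|U|$ and $\Sigma=\sum_{0\le i\le s/K}\log\Gamma(s-iK)$. Choose the edges of a matching one at a time. The matchings with $j$ edges have total weight at most $e^\Sigma(56N)^j/j!$. Since $j\le N/K$,
$$Z(H[U])\le e^\Sigma(56K)^{N/K}\sum_j\frac{(N/K)^j}{j!}= e^\Sigma(56eK)^{N/K}.$$
For the lower bound, let $J$ be the number of integers $i\ge0$ with $s-iK\ge qN$. The matchings with $J$ edges have total weight at least $e^\Sigma N^J/J!\ge e^\Sigma$.

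Finally, $\Sigma$ is an upper Riemann sum of an increasing function, and $0\le\Sigma-\psi_{qN}(s)\le K\log(1/q)$. Choose $K_0$ so that $\log(56eK)/K\le\zeta/2$ for all $K\ge K_0$. $\square$

Let $B\in\mathcal F$ be a molecule on $\{1,\dots,k\}$ that is not tame, and put $\Omega=[1,\infty)^k$. The Hessian of $\log P_B$ has a positive eigenvalue at some interior point of $\Omega$. So we can fix an integer $\ell\ge1$ for which
$$\phi(x)=\ell\log P_B(x)+\sum_i\log x_i$$
is not concave on the interior of $\Omega$.

**Claim 16.** *For some $q\in(0,\infty)^k$, the function $f(x)=\phi(x)-\langle q,x\rangle$ has at least two maximizers on $\Omega$.*

*Proof.* Since $\phi$ grows logarithmically, $\phi^*(q)=\max_{x\in\Omega}(\phi(x)-\langle q,x\rangle)$ is attained for every $q>0$. The maximizers are bounded, locally uniformly in $q$. Suppose that the maximizer $x(q)$ is always unique. By Danskin's theorem, $\phi^*$ is then differentiable, with $\nabla\phi^*(q)=-x(q)$.

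Fix an interior point $x^0$ and consider $\phi^*(q)+\langle q,x^0\rangle$. It is at least $\phi(\mathbf 1)+\langle q,x^0-\mathbf 1\rangle$, so it tends to infinity as $\|q\|\to\infty$. It also tends to infinity if $q$ stays bounded and some $q_i\to0$, as one sees by taking $x_i=1/q_i$. Hence it has a minimizer $q>0$, and there $x(q)=x^0$.

Thus $\phi$ has a supporting hyperplane from above at every interior point. This makes $\phi$ concave on the interior, a contradiction. $\square$

Fix such a $q$ and let $f^*=\max_\Omega f$. The maximizers form a compact set, and we may assume that they differ in the first coordinate. Let $a<b$ be the least and greatest values of $x_1$ on this set.

Fix also an edge $E(k_1,\rho)\in\mathcal F$ with $k_1\ge2$ and $\rho>0$. Define
$$\chi(s,s')=\log\Big(1+\frac\rho s+\frac\rho{s'}\Big)+\vartheta\,(s+s'),$$
where $\vartheta$ is chosen so that $\chi(a,a)=\chi(b,b)$. The function $\chi$ is symmetric and convex in each variable, and its mixed derivative is strictly negative. Hence $\gamma=\chi(a,b)-\chi(a,a)>0$.

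Let $G$ be a cubic graph on $n$ vertices, and let $\mathrm{mc}(G)$ be the size of its largest cut. For $\kappa>0$ and $x=(x^u)_{u\in V(G)}\in\Omega^n$, put
$$\Phi(x)=\sum_uf(x^u)+\kappa\sum_{uv\in E(G)}\chi(x_1^u,x_1^v).$$

**Claim 17.** *For every $\zeta>0$ and all sufficiently small $\kappa>0$, every cubic graph $G$ satisfies*
$$0\le\max\Phi-n\big(f^*+\tfrac32\kappa\chi(a,a)\big)-\kappa\gamma\,\mathrm{mc}(G)\le\zeta\kappa\gamma n .$$

*Proof.* For the lower bound, take a largest cut. Assign a maximizer of $f$ with $x_1=a$ to one side, and one with $x_1=b$ to the other.

For the upper bound, convexity in each variable shows that the maximum of $\sum_{uv}\chi$ over $[a,b]^n$ is attained at a corner. So it equals $\frac32n\chi(a,a)+\gamma\,\mathrm{mc}(G)$. On $[1,\infty)^2$ the function $\chi$ is $c_1$-Lipschitz in each variable, where $c_1=\rho+|\vartheta|$. Let $d(x)$ be the distance from $x_1$ to $[a,b]$. Projecting each $x_1^u$ onto $[a,b]$ gives
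$$\max\Phi\le n\max_{x\in\Omega}\big[f(x)+3\kappa c_1d(x)\big]+\kappa\big(\tfrac32n\chi(a,a)+\gamma\,\mathrm{mc}(G)\big).$$
As $\kappa\to0$, the maximizers of the bracket stay bounded and approach the set of maximizers of $f$, where $d=0$. So the maximum of the bracket is $f^*+o(\kappa)$. $\square$

*Proof (of Theorem 3(b)).* MAX-CUT is APX-hard on cubic graphs [1, 4], and $\mathrm{mc}(G)\ge3n/4$. So there is $\zeta>0$ for which computing $\mathrm{mc}(G)$ within $5\zeta n$ is NP-hard.

Fix a rational $\kappa\le1/3$ that satisfies Claim 17 and has $q_1':=q_1-3\kappa\vartheta>0$. Put $q'_i=q_i$ for $i>1$. Choose an edge $E(K+1,\lambda)\in\mathcal F$ with $\lambda>0$, where $K$ is large enough for Lemma 15 with error $\zeta'=\zeta\kappa\gamma/(k(\ell+1))$. Finally, let $t$ be a large integer with $\kappa t$ an integer, and put $N=(\ell+1)t$. None of these choices depends on $G$.

*The base system $\mathcal S_0$.* For each $u\in V(G)$, take $\ell t$ disjoint copies of $B$. Let the *class* $C_{u,i}$ consist of the $i$-th vertices of these copies and $t$ new *spare* vertices. Thus $|C_{u,i}|=N$.

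For each edge $uv$ of $G$, add $\kappa t$ *links*. A link consists of two copies of $E(k_1,\rho)$ that share one new vertex. One copy contains a spare vertex of $C_{u,1}$, the other contains a spare vertex of $C_{v,1}$, and all remaining vertices are new. Since $3\kappa\le1$, the links can be chosen disjoint.

Give all vertices of $C_{u,i}$ the variable $x_i^u$, and give all other vertices the value $1$. The monomer polynomial $Z_0(x)$ of $\mathcal S_0$ then satisfies
$$\log Z_0(x)=t\sum_u\phi(x^u)+\kappa t\sum_{uv\in E(G)}\log\Big(1+\frac\rho{x_1^u}+\frac\rho{x_1^v}\Big). \tag{6}$$

*The long edges.* On each class $C_{u,i}$, place a copy of a hypergraph $H_i$ from Lemma 15, with parameter $q'_i/(\ell+1)$ and activity $\lambda/(1+\lambda)$.

Realize each edge $e$ of $H_i$ by two copies of $E(K+1,\lambda)$. The first lies on $e\cup\{v_e\}$, where $v_e$ is new. The second lies on $v_e$ and $K$ further new vertices. Together they contribute $\lambda$ when $e$ is used and $1+\lambda$ when it is not. Up to a constant factor, this is activity $\lambda/(1+\lambda)$.

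Call the resulting system $\mathcal S$. It is linear, because every molecule of $\mathcal S_0$ meets every class in at most one vertex. It has bounded degree and $O(n)$ vertices. The $H_i$ are fixed hypergraphs, so $\mathcal S$ is constructed in deterministic polynomial time.

*The estimate.* For a packing of $\mathcal S_0$, let $s_{u,i}$ be the number of uncovered vertices in $C_{u,i}$. Define
$$Z'=\sum_{\text{packings of }\mathcal S_0}(\text{weight})\prod_{u,i}\exp\psi_{q_i't}(s_{u,i}).$$
By Lemma 15, there is a constant $c_2$ independent of $G$ such that
$$|\log Z(\mathcal S)-c_2n-\log Z'|\le kn\zeta'N=\zeta\kappa\gamma tn .$$

Each factor of $Z'$ equals $\max_{x\ge1}x^{s_{u,i}}e^{-q'_it(x-1)}$. Its maximizer takes at most $N+1$ values as the packing varies. Grouping the packings by their maximizers gives
$$Z''\le Z'\le(N+1)^{kn}Z'',\qquad Z''=\max_{x\in\Omega^n}Z_0(x)\prod_{u,i}e^{-q'_it(x_i^u-1)} .$$
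By (6) and the definition of $q'$,
$$\log Z''=t\max\Phi+tn\sum_iq'_i .$$
For large $t$ we have $k\log(N+1)\le\zeta\kappa\gamma t$. Together with Claim 17, this yields a constant $c_3$ independent of $G$ such that
$$\big|\log Z(\mathcal S)-c_3n-t\kappa\gamma\,\mathrm{mc}(G)\big|\le3\zeta t\kappa\gamma n .$$

Suppose that $Z(\mathcal S)$ is known within a factor $e^{\zeta t\kappa\gamma n}$. Using fixed rational approximations of the constants, we obtain $\mathrm{mc}(G)$ within $5\zeta n$. Since $\mathcal S$ has $O(n)$ vertices, the theorem follows. $\square$

## 4 Summary, Discussion, and Further Research

Theorem 3 classifies every linear packing problem that allows long edges. Unless NP = RP, such a problem has an FPRAS exactly when its molecules are tame. There is no intermediate complexity, and the boundary case is tractable.

Counting the matchings of a graph lies exactly on this boundary. At activity $1$ the problem stays tractable after adding any linear arrangement of tame edges. At activity $1.01$ it is still tractable on graphs [12]. But it becomes inapproximable once edges of a single sufficiently large size are allowed, however small their positive activity. This is the proof above with $B=E(k_1,\rho)=E(2,1.01)$.

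The algorithm needs the explicit description of a molecule only to sample and count its sets under external fields and to choose $W$. It therefore also applies to the bases of a matroid, which form a tame molecule [3] and can be sampled and approximately counted efficiently [2].

The results have two limits. First, the assumption of long edges in Theorem 3(b) cannot be dropped. For example, the FPRAS for rainbow matchings in [7] covers linear 3-partite 3-uniform hypergraphs at activity $1$, although $E(3,1)$ is not tame. In particular, we do not settle the question from [8] about unweighted hypergraphs of a fixed edge size, and we do not close the gap in [18]. For linear $k$-uniform hypergraphs with $k\ge3$, the threshold lies between $1/(k-1)$ and $(k-1)^{k-1}/(k-2)^k$. It would be interesting to know whether the upper value is correct.

Second, our algorithm is randomized. By Remark 11, an FPTAS for all linear systems of tame molecules would derandomize the permanent. Linear hypergraphs with $\lambda_e(|e|-1)\le1$ are a natural first case.
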